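\documentclass[12pt]{amsart}
\usepackage{url,cite,hyperref,amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\textup{nuc}}}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\drr}{drr}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Prim}{Prim}
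\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Slow dimension growth and locally nilpotent groups]{Nuclear dimension, slow dimension growth and locally nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a separable unital C*-algebra of finite nuclear dimension whose quotients all have traces, the obstructions to comparison by traces come from finite dimensional representations. In particular the radius of comparison is at most half the nuclear dimension, and the stable rank is finite. We deduce that the slow dimension growth theorem of Toms and Winter remains true when subhomogeneous building blocks are replaced by these algebras. It follows that if a countable group has a locally nilpotent subgroup of finite index, then every simple quotient of its C*-algebra has decomposition rank at most one and is classified by its Elliott invariant. This removes the finite generation hypothesis from theorems of Eckhardt, Gillaspy and McKenney on virtually nilpotent groups.
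\end{abstract}

\section{Introduction}

Unital, separable, simple, nuclear C*-algebras that are $\JS$-stable and satisfy the universal coefficient theorem (UCT) are classified by $K$-theory and traces \cite{GLN,EGLN,TWW,CETWW,CGSTW}. Two theorems allow one to deduce $\JS$-stability from a dimension estimate. Winter proved that finite nuclear dimension suffices \cite{Winter12}. Toms and Winter proved that an inductive limit of subhomogeneous algebras may have building blocks of unbounded dimension, provided that the dimension grows more slowly than the matrix sizes \cite{Toms11,Winter12}.

Irreducible representations of virtually nilpotent groups generate simple nuclear C*-algebras \cite{Poguntke}, and a series of papers has brought these algebras within the reach of classification. Eckhardt and McKenney obtained finite nuclear dimension for nilpotent groups \cite{EM}, and Eckhardt and Gillaspy obtained the UCT \cite{EG}. The three authors together then proved that virtually nilpotent groups have C*-algebras of finite decomposition rank \cite{EGM}, and Eckhardt established the UCT for the primitive quotients \cite{Eckhardt24}. Eckhardt and Wu have since proved finite nuclear dimension for virtually polycyclic groups \cite{EW}. In all of these theorems the group is finitely generated.

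When $G$ is infinitely generated, a simple quotient of $C^*(G)$ is an inductive limit of algebras covered by \cite{EGM}. Their dimensions need not be bounded and they need not be subhomogeneous, so neither of the two theorems above applies. The difficulty is a real one. Villadsen's algebra \cite{Villadsen}, which is not $\JS$-stable, is a quotient of the C*-algebra of a locally virtually abelian group (Remark \ref{rem:sharp}).

Our main result on groups (Theorem \ref{thm:main}) is that this cannot happen if $G$ is countable and has a locally nilpotent subgroup of finite index. Every infinite dimensional simple quotient of $C^*(G)$ is then $\JS$-stable, has decomposition rank at most one and satisfies the UCT. No assumption is made on the rank of $G$, on its nilpotency class or on the traces of the quotient. In particular every irreducible representation of every countable virtually nilpotent group generates a C*-algebra that is classified by its Elliott invariant.

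The proof rests on a theorem about nuclear dimension that has nothing to do with groups. Let $A$ be separable and unital with finite nuclear dimension, and suppose that every nonzero quotient of $A$ has a trace. Algebras of finite decomposition rank are examples. Write $d_k$ for the covering dimension of the space of $k$-dimensional irreducible representations of $A$. We show (Corollary \ref{cor:comparison}) that $a$ is Cuntz below $b$ as soon as $d_\tau(a)<d_\tau(b)$ for every trace $\tau$ and
\[
\rank\sigma(b)-\rank\sigma(a)\geq\lfloor d_k/2\rfloor
\]
for every $k$ and every $k$-dimensional irreducible representation $\sigma$. The only condition beyond the tracial one is thus the familiar stable range condition for vector bundles. For the radius of comparison and the stable rank we obtain
\[
\rc(A)\leq\tfrac12\sup_k\frac{d_k}{k}\leq\tfrac12\dimnuc(A),\qquad
\sr(A)\leq\max\bigl\{2,\lfloor\tfrac12\dimnuc(A)\rfloor+1\bigr\}.
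\]
In fact we compute $\sr(A)$ up to the distinction between $1$ and $2$ (Corollary \ref{cor:sr}). It follows that a simple, infinite dimensional, unital C*-algebra is $\JS$-stable whenever it is locally approximated by such algebras with $\sup_k d_k/k$ tending to zero (Theorem \ref{thm:slow}). For stably finite algebras this one criterion contains both finite nuclear dimension and slow dimension growth.

Comparison results of this kind were known in two opposite situations. Toms proved them for recursive subhomogeneous algebras \cite{Toms09}, where all irreducible representations have bounded dimension. At the other extreme, finite nuclear dimension implies $\JS$-stability for simple non-elementary algebras \cite{Winter12} and for several classes of non-simple algebras \cite{RT}. A recent preprint extends this to all separable algebras without elementary subquotients \cite{OAI1}. In between lie algebras such as the C*-algebra of the discrete Heisenberg group, whose irreducible representations have every possible dimension. There the general result is Robert's theorem that nuclear dimension $d$ implies $d$-comparison \cite{Robert}. It loses a multiplicative factor of $d+1$, which is fatal in a limit where $d\to\infty$. We know of no earlier general bound on the radius of comparison or the stable rank in terms of nuclear dimension.

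The paper is organized as follows. Section \ref{sec:small} shows that tracially very small elements can be compared with large ones, and that elements can be roughly divided away from representations of low dimension. The constants there are poor. In Section \ref{sec:gp} we study matrices that we would like to be bounded below. A classical general position argument makes them so in every finite dimensional representation. We then use Section \ref{sec:small} to remove a fixed proportion of the remaining kernel, repeatedly, and finally all of it. The poor constants only affect the dimension at which we pass from the first method to the second, so they do not appear in the result. Gaining a fixed proportion at each step is an idea from \cite{Winter12}, and a related passage from weak to strong comparison appears in \cite{APTV}. Section \ref{sec:slow} proves the slow dimension growth theorem, and Section \ref{sec:groups} applies it to groups. The point there is that in a nilpotent group $2\ell$ elements suffice to force representations of dimension $2^\ell$, while the dimension of the space of such representations grows only linearly with the number of generators.

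\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and definitions}
Throughout, $A$ denotes a separable unital C*-algebra. A \textbf{trace} is a tracial state, and $T(A)$ is the set of traces. We extend traces to $M_n(A)$ without normalizing, so that $\tau(1_n)=n$. For positive $a\in M_n(A)$ we put $d_\tau(a)=\lim_k\tau(a^{1/k})$. This is the trace of the support projection of $a$ in $M_n(\pi_\tau(A)'')$. The hereditary subalgebra of $M_n(A)$ generated by $a$ is denoted by $\her(a)$.

We say that $A$ is \textbf{QTS} if every nonzero quotient of $A$ has a trace. It is enough to check this on simple quotients. Algebras of finite decomposition rank are QTS because their quotients are quasidiagonal \cite{KW}. Quotients of C*-algebras of amenable groups are QTS, since such a group fixes a state under conjugation.

\subsubsection{}\label{sec:primk}
Let $I_K=I_K(A)$ be the intersection of the kernels of the irreducible representations of dimension less than $K$. The irreducible representations of $A/I_K$ have dimension less than $K$, and those of $I_K$ have dimension at least $K$. Let $\Prim_k(A)$ be the spectrum of the $k$-homogeneous algebra $I_k/I_{k+1}$. It is locally compact, Hausdorff and second countable. By local triviality of homogeneous algebras, each point has arbitrarily small compact neighborhoods $Y$ for which there is a surjection $A\to C(Y,M_k)$ whose point evaluations are the representations in $Y$.

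\begin{definition}
Let $d_k(A)$ be the covering dimension of $\Prim_k(A)$, with $d_k(A)=0$ if this space is empty. The \textbf{dimension-rank ratio} of $A$ is
\[
\drr(A)=\sup_{k\geq1}d_k(A)/k .
\]
\end{definition}

For homogeneous algebras this is the ratio considered in \cite{Toms06}.

\subsection{Cuntz comparison}
We write $a\precsim b$ for Cuntz subequivalence in $M_\infty(A)_+$ and $[a]$ for the Cuntz class of $a$. The following facts \cite{Rordam92,KR} will be used without further comment.
\begin{enumerate}
\item If $\|a-b\|\leq\eps$, then $(a-\eps)_+\precsim b$.
\item If $a\precsim b$ and $\eps>0$, then $(a-\eps)_+\precsim(b-\eta)_+$ for some $\eta>0$, and there is a rectangular matrix $S$ over $A$ with $S^*S=(a-\eps)_+$ and $SS^*\in\her(b)$.
\item We have $a+b\precsim a\oplus b$, with equivalence if $ab=0$.
\end{enumerate}
For exact QTS algebras, the \textbf{radius of comparison} $\rc(A)$ is the infimum of the $r\geq0$ such that $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for all $\tau\in T(A)$ \cite{Toms06}. A simple exact algebra has \textbf{strict comparison} if this implication holds with $r=0$.

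\begin{lemma}\label{lem:complement}
Let $t\in M_m(A)_+$ and $z\in\her(t)_+$, and let $g:[0,\infty)\to[0,1]$ be continuous with $g(0)=1$. Then $t'=g(z)tg(z)$ belongs to $\her(t)$, and $d_\tau(t')\geq d_\tau(t)-d_\tau(z)$ for every trace $\tau$.
\end{lemma}
\begin{proof}
The element $f=1-g(z)$ lies in $C^*(z)\subseteq\her(t)$, so $t'\in\her(t)$. Since $t\leq2t'+2ftf$ and $ftf\precsim z$, we have $t\precsim t'\oplus z$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $A$ be exact and QTS, and let $x,y\in M_\infty(A)_+$ satisfy $d_\tau(x)<d_\tau(y)$ for all $\tau\in T(A)$. For every $\eps>0$ there is an $M\geq1$ with $M[(x-\eps)_+]\leq M[y]$.
\end{lemma}
\begin{proof}
No trace vanishes on $y$, so $y$ is full by QTS. Hence the states of the Cuntz semigroup normalized at $[y]$ are multiples of dimension functions. If $D$ is a dimension function, then $a\mapsto\sup_{\eta>0}D((a-\eta)_+)$ equals $d_\tau$ for some trace $\tau$, by \cite{BH,Haagerup}. Thus $D((x-\eps)_+)\leq d_\tau(x)<d_\tau(y)\leq D(y)$. By \cite[Proposition 2.1]{OPR} this gives $(M+1)[(x-\eps)_+]\leq M[y]$ for some $M$.
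\end{proof}

\subsection{Nuclear dimension and $\JS$-stability}
We refer to \cite{KW,WZ10} for the definitions of decomposition rank and nuclear dimension. Nuclear dimension does not increase on passing to ideals, quotients or matrix algebras. Its finiteness is preserved by extensions and by tensoring with $C[0,1]$, and $\dimnuc C(Y)=\dim Y$ \cite{WZ10}. By \ref{sec:primk} and the countable sum theorem of dimension theory, it follows that
\begin{equation}\label{eq:dk}
d_k(A)\leq\dimnuc(A)\quad\text{for all }k.
\end{equation}
We use the approximations in the following form. Here $A_\infty=\ell^\infty(A)/c_0(A)$.

\begin{theorem}[{\cite[Proposition 3.2]{WZ10}, \cite[Section 2]{Robert}}]\label{thm:colors}
Suppose that $\dimnuc(A)\leq d$. For $j=0,\dots,d$ there are finite dimensional C*-algebras $F_{j,i}$, $i\in\N$, and completely positive contractive order zero maps
\[
A\xrightarrow{\ \psi_j\ }Q_j:=\prod_iF_{j,i}\Big/\bigoplus_iF_{j,i}\xrightarrow{\ \varphi_j\ }A_\infty
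\]
such that $\sum_j\varphi_j\psi_j$ is the diagonal embedding.
\end{theorem}

Order zero maps and their matrix amplifications preserve Cuntz subequivalence \cite{WZ09}. We also need two results from the structure theory of simple algebras. The first combines Thiel's work on ranks with \cite{Winter12}.

\begin{theorem}[\cite{Thiel}]\label{thm:thiel}
A simple, separable, unital, infinite dimensional C*-algebra with stable rank one, strict comparison and locally finite nuclear dimension is $\JS$-stable.
\end{theorem}

\begin{theorem}[\cite{CETWW,TWW}]\label{thm:dr1}
A simple, separable, unital, nuclear, $\JS$-stable C*-algebra has nuclear dimension at most one. If it also has a trace and satisfies the UCT, then it has decomposition rank at most one.
\end{theorem}

\subsection{Representation theory facts}
A group is \textbf{locally nilpotent} if its finitely generated subgroups are nilpotent. We write $h(H)$ for the Hirsch length of a virtually polycyclic group $H$, and $Z_j(N)$ for the upper central series of $N$.

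\begin{theorem}\label{thm:groupfacts}
Let $H$ be a countable virtually nilpotent group.
\begin{enumerate}
\item Every primitive ideal of $C^*(H)$ is maximal \textup{\cite{Poguntke}}.
\item If $H$ is finitely generated, then $C^*(H)$ has finite decomposition rank \textup{\cite{EGM}}.
\item If $H$ is finitely generated and virtually abelian, then $\dimnuc C^*(H)=h(H)$ \textup{\cite{CLMW}}.
\end{enumerate}
\end{theorem}

The \textbf{twist class} of a finite dimensional irreducible unitary representation $\rho$ of $N$ is the set of representations $\chi\otimes\rho$ with $\chi\in\mathrm{Hom}(N,\T)$. It is closed in the spectrum of $C^*(N)$. Indeed, the corresponding quotient embeds in $C(\mathrm{Hom}(N,\T),M_{\dim\rho})$, and so its irreducible representations are the point evaluations.

\begin{theorem}[{\cite[Theorem 6.6]{LM}}]\label{thm:LM}
Let $N$ be a finitely generated nilpotent group. In each finite dimension there are only finitely many twist classes, and each contains a representation with finite image.
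\end{theorem}

In particular, for every $K$ there is a finite index subgroup of $N$ that acts by scalars in all irreducible representations of dimension less than $K$.

\section{Comparison and division of small elements}\label{sec:small}

In this section $\dimnuc(A)\leq d<\infty$. Part (1) of the next lemma is extracted from Robert's proof of $d$-comparison \cite{Robert}. Part (2) is a variant of the divisibility results of Robert and Tikuisis \cite{RT}.

\begin{lemma}\label{lem:colors}
Let $x\in M_n(A)_+$ and $\eps>0$.
\begin{enumerate}
\item Let $y_0,\dots,y_d\in M_\infty(A)_+$, and suppose that $M[x]\leq M[y_j]$ for some $M\geq1$ and all $j$. Then there are positive $z_j\in\her(y_j)$ with
\[
z_j\precsim x\quad\text{and}\quad[(x-\eps)_+]\leq\sum_{j=0}^d[z_j].
\]
\item Suppose that $x\in M_n(I_K)$. Then there are positive $z_0,\dots,z_d\in\her(x)$ with
\[
K[z_j]\leq(n+1)[1]\quad\text{and}\quad[(x-\eps)_+]\leq K\sum_{j=0}^d[z_j].
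\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use the notation of Theorem \ref{thm:colors}. For a positive matrix $w$ over $Q_j$, fix a positive lift $(w_i)$ and let $w^{(t)}$ be the class of the sequence of spectral projections $\chi_{(t,\infty)}(w_i)$. Then $(w-t)_+\leq\|w\|w^{(t)}$ and $w^{(t)}\precsim w$. If a projection is Cuntz below a direct sum of positive elements, it remains so when each summand $w$ is replaced by $w^{(t)}$ for small $t$. Projections over $Q_j$ are compared by their ranks in the simple summands of $F_{j,i}$ for all large $i$. We refer to these summands as blocks.

Put $x'=(x-\eps/4)_+$ and $p_j=\psi_j(x')^{(\eta)}$, where $\eta=\eps/(4d+4)$. The sum $\sum_j\varphi_j((\psi_j(x')-\eta)_+)$ is within $\eps/4$ of $x'$. Moreover $\varphi_j\psi_j(a)\leq a$ for all $a\geq0$. Hence over $A_\infty$ we have
\begin{equation}\label{eq:pj}
[(x-\eps/2)_+]\leq\sum_j[\varphi_j(p_j)]\quad\text{and}\quad\varphi_j(p_j)\precsim x.
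\end{equation}

In case (1) we have $M[p_j]\leq M[\psi_j(y_j)]$, and so $M[p_j]\leq M[\psi_j(y_j)^{(t)}]$ for small $t$. Comparing ranks gives $p_j\precsim\psi_j(y_j)$. Thus $w_j:=\varphi_j(p_j)$ is Cuntz below both $x$ and $y_j$.

In case (2), let $J$ be the ideal generated by the elements $a\in A_+$ with $K[a]\leq[1]$. If $\sigma$ is irreducible of dimension at least $K$, Glimm's lemma (see \cite[Section 3]{RR}) gives an order zero map $\theta:M_K\to A$ with $\sigma\circ\theta\neq0$. Then $\theta(e_{11})\in J\setminus\ker\sigma$. Therefore $I_K\subseteq J$, and $x'\precsim a_1\oplus\dots\oplus a_l$ for some $a_s\in A_+$ with $K[a_s]\leq[1]$. Applying $\psi_j$, we find projections $q_s\precsim\psi_j(a_s)$ with $p_j\precsim\bigoplus_sq_s$. For small $t$, the projection $u=\psi_j(1)^{(t)}$ satisfies $K[q_s]\leq[u]$ for all $s$, and $[p_j]\leq n[u]$. So for large $i$, in every block where $p_j\neq0$ we have
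\[
\rank u\geq K\quad\text{and}\quad\rank p_j\leq n\rank u.
\]
Choose $r_j\leq p_j$ of rank $\lceil(\rank p_j)/K\rceil$ in each block. Then $[p_j]\leq K[r_j]\leq(n+1)[u]$. Thus $w_j:=\varphi_j(r_j)$ satisfies $w_j\precsim x$, $K[w_j]\leq(n+1)[1]$ and $[\varphi_j(p_j)]\leq K[w_j]$.

It remains to return to $A$. Put $L=1$ in case (1) and $L=K$ in case (2). By \eqref{eq:pj} there is a $t>0$ with $[(x-3\eps/4)_+]\leq L\sum_j[(w_j-2t)_+]$. Lift $w_j$ to a sequence of positive elements $w_{j,i}$. For large $i$ we have $[(x-\eps)_+]\leq L\sum_j[(w_{j,i}-2t)_+]$, and $(w_{j,i}-t)_+$ satisfies in $A$ the upper bounds found above for $w_j$. Fix such an $i$, and let $z_j$ be an element of $\her(y_j)$, respectively $\her(x)$, that is Cuntz equivalent to $(w_{j,i}-2t)_+$.
\end{proof}

\begin{proposition}\label{prop:small}
Suppose in addition that $A$ is QTS. Let $x,y\in M_\infty(A)_+$ and $\delta>0$. If $d_\tau(x)\leq\delta$ and $d_\tau(y)>(d+1)^3\delta$ for all $\tau\in T(A)$, then $x\precsim y$.
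\end{proposition}
\begin{proof}
Fix $\eps>0$. We claim that if $t\in M_\infty(A)_+$ satisfies $d_\tau(t)>(d+1)\delta$ for all $\tau$, then $\her(t)$ contains orthogonal positive elements $s$ and $t'$ with
\[
(d+1)[(x-\eps)_+]\leq(d+1)[s]\quad\text{and}\quad d_\tau(t')\geq d_\tau(t)-(d+1)^2\delta\quad\text{for all }\tau.
\]
Let $X$ be the direct sum of $d+1$ copies of $x$. By Lemma \ref{lem:stable}, $M[(X-\eps/4)_+]\leq M[t]$ for some $M$. Apply Lemma \ref{lem:colors}(1) with every $y_j$ equal to $t$, and let $z=\sum_jz_j\in\her(t)$. Then $[z]\leq(d+1)[X]$ and $[(X-\eps/2)_+]\leq(d+1)[z]$. Choose $\eta>0$ with $[(X-\eps)_+]\leq(d+1)[(z-\eta)_+]$. Put $s=(z-\eta)_+$ and $t'=g(z)tg(z)$, where $g(0)=1$ and $g$ vanishes on $[\eta,\infty)$. Since $d_\tau(z)\leq(d+1)^2\delta$, the claim follows from Lemma \ref{lem:complement}.

We apply the claim $d+1$ times, starting from $t=y$ and replacing $t$ by $t'$ each time. This is possible because $(d+1)^3-d(d+1)^2\geq d+1$. We obtain pairwise orthogonal $s_0,\dots,s_d\in\her(y)$ with $(d+1)[(x-\eps)_+]\leq(d+1)[s_j]$. Lemma \ref{lem:colors}(1) now gives $(x-2\eps)_+\precsim s_0+\dots+s_d\precsim y$. Since $\eps$ was arbitrary, $x\precsim y$.
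\end{proof}

\section{General position in algebras of finite nuclear dimension}\label{sec:gp}

The following setup is used throughout this section.

\begin{definition}\label{def:regular}
Let $b\in M_m(A)_+$, and let $e\in M_n(A)$ be a positive contraction. Let $E=E(b,e)$ be the closure of $bM_{m,n}(A)e$. For $T\in E$ put
\[
R(T)=T^*T+1-e\in M_n(A)_+.
\]
We call $T$ \textbf{regular} if $R(T)$ is invertible. It is regular in a quotient or a representation of $A$ if the image of $R(T)$ there is invertible.
\end{definition}

Each of these conditions is open in $E$. If $b$ and $e$ are projections, a regular element is a left invertible map from $e$ to $b$. In any representation,
\begin{equation}\label{eq:kernel}
\ker R(T)=\{\xi:T\xi=0\text{ and }e\xi=\xi\}.
\end{equation}

\subsection{Representations of large dimension}
In this subsection $A$ is QTS with $\dimnuc(A)\leq d$, and $\gamma>0$ is such that
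\begin{equation}\label{eq:gap}
d_\tau(e)+\gamma\leq d_\tau(b)\quad\text{for all }\tau\in T(A).
\end{equation}
We first show that a small perturbation makes the kernel avoid any prescribed element of small trace.

\begin{lemma}\label{lem:perturb}
Let $U\subseteq E$ be open, $T\in U$ and $\eps,\eta>0$. Suppose that $z\in M_n(A)_+$ satisfies $d_\tau(z)\leq\delta$ for all $\tau$, where $0<(d+1)^3\delta<\gamma$. Then there is a $T'\in U$ such that, in every representation of $A$, each $\xi\in\ker R(T')$ satisfies
\[
\langle R(T)\xi,\xi\rangle\leq\eps\|\xi\|^2\quad\text{and}\quad(z-\eta)_+\xi=0.
\]
\end{lemma}
\begin{proof}
Let $f$ vanish on $[0,\eps]$ and equal $1-\sqrt{\eps/t}$ for $t\geq\eps$. Put $T_1=Tf(T^*T)=f(TT^*)T\in E$. Then $\|T_1-T\|\leq\sqrt\eps$, so after decreasing $\eps$ we may assume that $T_1\in U$. Note that $T_1\xi=0$ implies $\|T\xi\|^2\leq\eps\|\xi\|^2$.

Let $g:[0,\infty)\to[0,1]$ be continuous with $g(0)=1$ and $g=0$ on $[\eps,\infty)$. Put $y=g(TT^*)\,b\,g(TT^*)$, so that $yT_1=0$. We have $TT^*\in\her(b)$ and $d_\tau(TT^*)=d_\tau(T^*T)\leq d_\tau(e)$. By Lemma \ref{lem:complement} and \eqref{eq:gap}, $y\in\her(b)$ and $d_\tau(y)\geq\gamma$ for all $\tau$. Hence $z\precsim y$ by Proposition \ref{prop:small}. Choose $S\in M_{m,n}(A)$ with $S^*S=(z-\eta)_+$ and $SS^*\in\her(y)$. Then $Se\in E$ and $S^*T_1=0$.

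Let $T'=T_1+sSe$, with $s>0$ so small that $T'\in U$. If $\xi\in\ker R(T')$, then $e\xi=\xi$ and $T_1\xi+sS\xi=0$ by \eqref{eq:kernel}. The two summands are orthogonal, so $T_1\xi=0$ and $S\xi=0$. Since $\langle R(T)\xi,\xi\rangle=\|T\xi\|^2$, both conclusions follow.
\end{proof}

\begin{proposition}\label{prop:large}
Let $K>(d+1)^4(n+1)/\gamma$. Every $T\in E$ that is regular in $A/I_K$ is a limit of regular elements of $E$.
\end{proposition}
\begin{proof}
Let $U\subseteq E$ be a nonempty open set of elements that are regular in $A/I_K$. We must show that $U$ contains a regular element. Put
\[
\delta=\frac{(d+1)(n+1)}{K}\quad\text{and}\quad\kappa=\frac1{K(d+1)},
\]
so that $(d+1)^3\delta<\gamma$. For $T\in U$ we measure the size of the kernel by
\[
\Delta(T)=\sup_{\tau\in T(A)}\bigl(n-d_\tau(R(T))\bigr).
\]
Suppose that $\Delta(T)<r$. Choose continuous functions $g_k$, each equal to $1$ near $0$, that decrease to $\chi_{\{0\}}$ on $[0,\infty)$. Since $T(A)$ is compact, $\tau(g_k(R(T)))<r$ for some $k$ and all $\tau$. Thus for all small $\lambda>0$, the element $x=(2\lambda-R(T))_+$ satisfies
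\begin{equation}\label{eq:x}
d_\tau(x)\leq r\ \text{ for all }\tau,\quad\text{and}\quad x\in M_n(I_K).
\end{equation}
The second statement holds because $R(T)$ is invertible modulo $I_K$. We write $x'=(x-\lambda)_+=(\lambda-R(T))_+$.

\medskip\noindent\textbf{The kernel can be made small.} We claim that $\Delta_0:=\inf_U\Delta$ is zero. If not, choose $T\in U$ and $r$ with $\Delta(T)<r<(1+\kappa)\Delta_0$, and let $\lambda$, $x$ and $x'$ be as above. Apply Lemma \ref{lem:colors}(2) to $x$ and $\lambda/2$, and let $z=\sum_jz_j\in\her(x)$. Then $d_\tau(z)\leq\delta$ for all $\tau$, and $[(x-\lambda/2)_+]\leq K(d+1)[z]$. Choose $\eta>0$ with $[x']\leq K(d+1)[(z-\eta)_+]$. Let $T'\in U$ be given by Lemma \ref{lem:perturb} with $\eps=\lambda/2$.

Fix a trace $\tau$ and work in $M_n(\pi_\tau(A)'')$. Let $P$ be the projection onto $\ker R(T')$. Let $q$, $q'$ and $s$ be the support projections of $x$, $x'$ and $(z-\eta)_+$. Then $q'\leq q$, $s\leq q$ and $\tau(s)\geq\kappa\tau(q')$. Vectors killed by $q'$ satisfy $\langle R(T)\xi,\xi\rangle\geq\lambda\|\xi\|^2$. By the choice of $T'$, it follows that $q'$ is injective on the range of $P$, and hence so is $q$. Since $sP=0$, the projection $q-s$ is also injective on the range of $P$. Therefore
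\[
\tau(P)\leq\tau(q')\quad\text{and}\quad\tau(P)\leq\tau(q)-\tau(s)\leq r-\kappa\tau(q').
\]
Together these give $(1+\kappa)\tau(P)\leq r$. As $\tau(P)=n-d_\tau(R(T'))$ and $\tau$ was arbitrary, we have $\Delta(T')\leq r/(1+\kappa)<\Delta_0$. This is a contradiction.

\medskip\noindent\textbf{A small kernel can be removed.} Choose $T\in U$ with $\Delta(T)<\delta$, and choose $\lambda$ so that \eqref{eq:x} holds with $r=\delta$. Apply Lemma \ref{lem:perturb} with $z=x$, $\eta=\lambda$ and $\eps=\lambda/2$ to obtain $T'\in U$. In any representation, a vector $\xi\in\ker R(T')$ satisfies $x'\xi=0$, and so
\[
\lambda\|\xi\|^2\leq\langle R(T)\xi,\xi\rangle\leq\tfrac\lambda2\|\xi\|^2.
\]
Thus $R(T')$ is injective in every representation. No state vanishes on such a positive element, so it is invertible.
\end{proof}

\subsection{Representations of small dimension}
The next lemma is the classical general position argument (compare \cite{Rieffel,Toms09}). It holds for every separable unital $A$.

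\begin{lemma}\label{lem:baire}
Suppose that for every $k$ and every $k$-dimensional irreducible representation $\sigma$ of $A$ we have
\begin{equation}\label{eq:rankgap}
\rank\sigma(b)-\rank\sigma(e)\geq\lfloor d_k(A)/2\rfloor.
\end{equation}
Then the elements that are regular in every finite dimensional irreducible representation are dense in $E$.
\end{lemma}
\begin{proof}
Fix $\sigma\in\Prim_k(A)$, and let $A\to C(Y,M_k)$ be as in \ref{sec:primk}, with $Y$ a small compact neighborhood of $\sigma$. Choose $t>0$ below the nonzero eigenvalues of $\sigma(b)$, and choose $t'\in(0,1)$ outside the spectrum of $\sigma(e)$. If $Y$ is small enough, then
\[
p=\chi_{(t,\infty)}(b|_Y)\quad\text{and}\quad q=\chi_{(t',1]}(e|_Y)
\]
are continuous functions of $b|_Y$ and $e|_Y$, and they define trivial bundles. Their ranks $s'$ and $s$ satisfy $s'-s\geq\lfloor d_k(A)/2\rfloor$. The map $T\mapsto p(T|_Y)q$ from $E$ to $C(Y,M_{s',s}(\C))$ is a bounded linear surjection, and hence is open. If $p(T|_Y)q$ is injective at every point, then $T$ is regular on $Y$ by \eqref{eq:kernel}.

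The pointwise injective functions form an open subset of $C(Y,M_{s',s}(\C))$, and we claim that it is dense. We may assume that $s\geq1$. The set $\Sigma$ of non-injective matrices is a finite union of submanifolds of real codimension at least $2(s'-s+1)>\dim Y$. Using a partition of unity, approximate a given function by one whose image lies in a finite union $\Pi$ of simplices of dimension at most $\dim Y$. The difference set $\Sigma-\Pi$ has measure zero, so an arbitrarily small translate of $\Pi$ misses $\Sigma$. This proves the claim.

Thus the elements that are regular on $Y$ contain a dense open subset of $E$. Countably many such sets $Y$ cover $\bigcup_k\Prim_k(A)$, and the Baire category theorem finishes the proof.
\end{proof}

\subsection{Comparison and stable rank}

\begin{theorem}\label{thm:gp}
Let $A$ be a separable unital QTS algebra of finite nuclear dimension. If $b$ and $e$ satisfy \eqref{eq:rankgap}, and satisfy \eqref{eq:gap} for some $\gamma>0$, then the regular elements are dense in $E(b,e)$.
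\end{theorem}
\begin{proof}
Choose $K$ as in Proposition \ref{prop:large}. All irreducible representations of $A/I_K$ are finite dimensional, so the dense set of Lemma \ref{lem:baire} consists of elements that are regular in $A/I_K$. Each of them is a limit of regular elements.
\end{proof}

\begin{corollary}\label{cor:comparison}
Let $A$ be a separable unital QTS algebra of finite nuclear dimension, and let $a,b\in M_\infty(A)_+$. Suppose that $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, and that $\rank\sigma(b)-\rank\sigma(a)\geq\lfloor d_k(A)/2\rfloor$ for all $k$ and all $\sigma\in\Prim_k(A)$. Then $a\precsim b$. In particular
\[
\rc(A)\leq\tfrac12\drr(A)\leq\tfrac12\dimnuc(A).
\]
\end{corollary}
\begin{proof}
Let $\eps>0$. Choose continuous $f,g:[0,\infty)\to[0,1]$ with $g(0)=0$, $gf=f$ and $f=1$ on $[\eps,\infty)$, and put $e=f(a)$. Then $d_\tau(e)\leq\tau(g(a))\leq d_\tau(a)$. The function $\tau\mapsto d_\tau(b)-\tau(g(a))$ is strictly positive and lower semicontinuous on $T(A)$, so \eqref{eq:gap} holds for some $\gamma>0$. By Theorem \ref{thm:gp} there is a regular $T\in E(b,e)$. With $a'=(a-\eps)_+$ we have $(1-e)a'=0$, and so $a'R(T)a'=a'T^*Ta'$. As $R(T)$ is invertible, $a'\precsim T^*T\precsim b$. Hence $a\precsim b$.

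For the last statement, apply the inequality $d_\tau(a)+\frac12\drr(A)<d_\tau(b)$ to the normalized trace of $\sigma\in\Prim_k(A)$. It gives $\rank\sigma(b)-\rank\sigma(a)>d_k(A)/2$. Finally use \eqref{eq:dk}.
\end{proof}

\begin{corollary}\label{cor:sr}
Let $A$ be a separable unital QTS algebra of finite nuclear dimension, and put
\[
s=1+\max_{k\geq1}\left\lceil\frac{\lfloor d_k(A)/2\rfloor}{k}\right\rceil.
\]
Then $s\leq\sr(A)\leq\max\{2,s\}$.
\end{corollary}
\begin{proof}
Let $m=\max\{2,s\}$, $b=1_m$ and $e=1$. Then \eqref{eq:gap} holds with $\gamma=1$, and \eqref{eq:rankgap} holds because $(m-1)k\geq\lfloor d_k(A)/2\rfloor$. The regular elements of $E(b,e)=A^m$ are the left invertible columns, so $\sr(A)\leq m$ by Theorem \ref{thm:gp}.

If $\Prim_k(A)$ is nonempty, the countable sum theorem shows that $A$ has a quotient $C(Y,M_k)$ with $\dim Y=d_k(A)$. This quotient has stable rank $1+\lceil\lfloor d_k(A)/2\rfloor/k\rceil$ by \cite{Rieffel}, which gives the lower bound.
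\end{proof}

By \cite{EW}, both corollaries apply to the C*-algebras of virtually polycyclic groups and to all of their quotients.

\section{$\JS$-stability from slow dimension growth}\label{sec:slow}

\begin{definition}\label{def:slow}
A separable unital C*-algebra $A$ has \textbf{slow nuclear dimension growth} if for every finite set $F\subseteq A$ and every $\eps>0$ there is a C*-subalgebra $B\subseteq A$, containing $1_A$, such that
\begin{enumerate}
\item $\dist(x,B)<\eps$ for all $x\in F$;
\item $B$ is QTS and has finite nuclear dimension;
\item $\drr(B)<\eps$.
\end{enumerate}
\end{definition}

By \eqref{eq:dk}, condition (3) holds if every representation of $B$ has dimension greater than $\dimnuc(B)/\eps$. For subhomogeneous $B$ it is the usual slow dimension growth condition.

\begin{theorem}\label{thm:slow}
Let $A$ be a simple, separable, unital, infinite dimensional C*-algebra. Then $A$ has slow nuclear dimension growth if and only if it is nuclear, $\JS$-stable and has a trace.
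\end{theorem}
\begin{proof}
If $A$ is nuclear and $\JS$-stable with a trace, we may take $B=A$ by Theorem \ref{thm:dr1}. For the converse, choose subalgebras $B_i$ as in Definition \ref{def:slow} with $\drr(B_i)\to0$ and $\dist(x,B_i)\to0$ for every $x\in A$. Then $A$ has locally finite nuclear dimension, and in particular is nuclear.

If we extend traces on the $B_i$ to states on $A$, then every weak* cluster point is a trace. Thus $A$ has a trace, and being simple it is finite. The same remark proves the following.
\begin{itemize}
\item[$(*)$] Let $w_i\in M_n(B_i)$ be self-adjoint with $w_i\to w$. If $\tau(w)>\gamma$ for all $\tau\in T(A)$, then for large $i$ we have $\tau(w_i)>\gamma$ for all $\tau\in T(B_i)$.
\end{itemize}
By Theorem \ref{thm:thiel} it suffices to prove strict comparison and stable rank one.

\medskip\noindent\textbf{Strict comparison.} Let $a,b\in M_n(A)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, and let $\eps>0$. For $t>0$ let $f_t$ be $0$ on $[0,t]$, $1$ on $[2t,\infty)$ and linear in between. By compactness of $T(A)$ there are $\eta,\gamma>0$ with $\tau(f_\eta(b)-f_{\eps/2}(a))>\gamma$ for all $\tau\in T(A)$. Choose positive $a_i,b_i\in M_n(B_i)$ converging to $a$ and $b$. By $(*)$, for large $i$ we have
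\[
d_\tau((a_i-\eps)_+)+\gamma<d_\tau((b_i-\eta)_+)\quad\text{for all }\tau\in T(B_i).
\]
Corollary \ref{cor:comparison} gives $\rc(B_i)\to0$. So for large $i$,
\[
(a-2\eps)_+\precsim(a_i-\eps)_+\precsim(b_i-\eta)_+\precsim b.
\]
Hence $a\precsim b$.

\medskip\noindent\textbf{Stable rank one.} Let $x\in A$ be non-invertible and let $0<\eps<1$. Since $A$ is finite, $0$ is in the spectrum of $x^*x$. Choose continuous $f,g,g_0:[0,\infty)\to[0,1]$ with
\[
f(0)=1,\qquad fg=0,\qquad gg_0=g_0,\qquad g_0=1\text{ on }[\eps^2,\infty).
\]
As $f(x^*x)\neq0$ and $A$ is simple, there is a $\gamma>0$ with $\tau(f(x^*x))>\gamma$ for all $\tau\in T(A)$. By $(*)$ we can find $B=B_i$ with $\drr(B)\leq\gamma$, and $y\in B$ with $\|y-x\|<\eps$, such that $\tau(f(y^*y))>\gamma$ for all $\tau\in T(B)$. Put $e=g(y^*y)$ and $e_0=g_0(y^*y)$. Then $ee_0=e_0$, $\|y-ye_0\|\leq\eps$ and $d_\tau(e)+\gamma\leq1$ for all $\tau\in T(B)$.

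The algebra $D=C([0,1],B)$ is QTS and has finite nuclear dimension. Since $d_k(D)\leq d_k(B)+1$, we have $\lfloor d_k(D)/2\rfloor\leq d_k(B)\leq\gamma k$. So Theorem \ref{thm:gp} applies in $D$ to $b=1$ and the constant function $e$. It gives a continuous path $(T_t)_{0\leq t\leq1}$ in $B$ such that every $R_t=T_t^*T_t+1-e$ is invertible and
\[
\|T_t-((1-t)+ty)e\|<\eps .
\]
Since $(1-e)e_0=0$, we have $R_t^{-1}T_t^*T_te_0=e_0$, and therefore
\[
T_se_0=\bigl(1+(T_s-T_t)R_t^{-1}T_t^*\bigr)T_te_0.
\]
The first factor is invertible when $|s-t|$ is small enough, uniformly in $t$. Hence there is an invertible $w$ with $T_1e_0=wT_0e_0=w(T_0+1-e)e_0$. Now $T_0+1-e$ is invertible because $\|T_0-e\|<1$, and the positive element $e_0$ is a limit of invertibles. So $T_1e_0$ is a limit of invertibles. Finally $\|T_1e_0-x\|<3\eps$.
\end{proof}

\begin{remark}
The recent preprint \cite{OAI2} shows that strict comparison alone implies $\JS$-stability for simple, separable, nuclear, non-elementary algebras. Granting this, the last step could be omitted. Our proofs use neither \cite{OAI1} nor \cite{OAI2}.
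\end{remark}

\section{Simple quotients of locally nilpotent groups}\label{sec:groups}

\subsection{Slow dimension growth}
We first show that a large dimension is always witnessed by a few group elements.

\begin{lemma}\label{lem:witness}
Let $\rho$ be an irreducible unitary representation of a finite nilpotent group $\Gamma$ on $V$, and let $\ell\geq0$. There is a set $W\subseteq\Gamma$ with $|W|\leq2\ell$ such that every nonzero $\rho(W)$-invariant subspace of $V$ has dimension at least $\min\{2^\ell,\dim V\}$.
\end{lemma}
\begin{proof}
We induct on $\ell$. If $\ell=0$ or $\dim V=1$, take $W=\emptyset$. Otherwise we may assume that $\rho$ is faithful, so that $\Gamma$ is non-abelian and its center acts by scalars. Choose $y\in Z_2(\Gamma)$ whose image in $\Gamma/Z(\Gamma)$ has prime order $p$. Then $\chi(g)=\rho([g,y])$ is a character of order $p$. Choose $x\in\Gamma$ with $\chi(x)\neq1$.

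The operator $\rho(y)$ has exactly $p$ eigenspaces. They are permuted cyclically by $\rho(x)$, and each has stabilizer $\Gamma_1=\ker\chi$. So $\Gamma_1$ acts irreducibly on an eigenspace $V_1$, which has dimension $(\dim V)/p$. Choose $W_1\subseteq\Gamma_1$ for $V_1$ and $\ell-1$, and put $W=W_1\cup\{x,y\}$. If $U\neq0$ is $\rho(W)$-invariant, then $\dim U=p\dim(U\cap V_1)$, and $U\cap V_1$ is $\rho(W_1)$-invariant. Hence $\dim U\geq p\min\{2^{\ell-1},(\dim V)/p\}$.
\end{proof}

\begin{proposition}\label{prop:groupslow}
Let $G$ be a countable group with a locally nilpotent subgroup of finite index. Every nonzero quotient $A$ of $C^*(G)$ with no nonzero finite dimensional representation has slow nuclear dimension growth.
\end{proposition}
\begin{proof}
Let $G_0\nor G$ be locally nilpotent of finite index $t$. For $H\leq G$ write $A_H$ for the image of $C^*(H)$ in $A$. Fix a finite set $S\subseteq G$ and $\eps>0$. It suffices to find a subalgebra that contains $A_{\langle S\rangle}$ and satisfies conditions (2) and (3) of Definition \ref{def:slow}. Choose $\ell$ with
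\begin{equation}\label{eq:ell}
t(|S|+2t\ell)<\eps\,2^\ell.
\end{equation}
There is a finitely generated $H\supseteq S$ such that $B=A_H$ has no nonzero representation of dimension less than $t2^\ell$. Otherwise a diagonal argument along an increasing sequence of subgroups would produce a finite dimensional representation of $A$. The group $N=H\cap G_0$ is finitely generated, nilpotent and normal of index at most $t$ in $H$. The algebra $B$ is QTS, and it has finite nuclear dimension by Theorem \ref{thm:groupfacts}. We have no control on this dimension, so we will pass to a subalgebra.

Choose $K>\dimnuc(B)/\eps$ and let $Q=B/I_K(B)$. If $Q=0$, then $\drr(B)<\eps$ by \eqref{eq:dk} and we are done. Otherwise let $Q_N$ be the image of $C^*(N)$ in $Q$. Every irreducible representation of $Q_N$ is a constituent of the restriction of one of $Q$. By Clifford theory its dimension is at least $2^\ell$ and less than $K$. By Theorem \ref{thm:LM}, the spectrum of $Q_N$ is therefore partitioned into finitely many closed sets by the twist classes of some representations $\rho_1,\dots,\rho_r$ of $N$ with finite image. Conjugation by $H$ permutes the corresponding central projections of $Q_N$, in orbits of size at most $t$. The orbit sums $P_1,\dots,P_s$ are central projections in $Q$ that add up to $1$.

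Lemma \ref{lem:witness} gives sets $W_i\subseteq N$ with $|W_i|\leq2\ell$ such that every nonzero $\rho_i(W_i)$-invariant subspace has dimension at least $2^\ell$. The same is then true for each twist of $\rho_i$. Let $H_j$ be the group generated by $S$ and by the $W_i$ for $i$ in the $j$th orbit. Let $D_j$ be the image of $C^*(H_j)$ in $P_jQ$. We make two estimates.

First, every irreducible representation $\sigma$ of $D_j$ has dimension at least $2^\ell$. Indeed, $\sigma$ is a subrepresentation of the restriction of an irreducible representation $\tilde\sigma$ of $P_jQ$. The restriction of $\tilde\sigma$ to $N$ is a direct sum of twists of the $\rho_i$ with $i$ in the $j$th orbit. The space of $\sigma$ has a nonzero projection to one of these summands, and this projection is invariant under the corresponding $W_i$.

Second, $\dimnuc(D_j)\leq t(|S|+2t\ell)$. Indeed, $N\cap H_j$ has index at most $t$ in $H_j$, so by Schreier's formula it is generated by at most $t(|S|+2t\ell)$ elements. By Theorem \ref{thm:LM}, its image in the unitary group of $D_j$ has a central subgroup of finite index. By Schur's theorem this image has finite commutator subgroup, so its Hirsch length is at most its number of generators. Thus $D_j$ is generated by a finitely generated virtually abelian group of Hirsch length at most $t(|S|+2t\ell)$, and Theorem \ref{thm:groupfacts}(3) applies.

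By \eqref{eq:dk} and \eqref{eq:ell}, the unital subalgebra $D=\bigoplus_jD_j$ of $Q$ has $\drr(D)<\eps$. Let $B'\subseteq B$ be the preimage of $D$. It contains $A_{\langle S\rangle}$, because $S\subseteq H_j$ for every $j$. It is an extension of $D$ by $I_K(B)$, so it has finite nuclear dimension. A simple quotient of $B'$ is either a quotient of $D$ or a unital quotient of the ideal $I_K(B)$, and in the second case it is a quotient of $B$. So $B'$ is QTS. Finally $\Prim_k(B')=\Prim_k(D)$ for $k<K$, and $\Prim_k(B')=\Prim_k(B)$ for $k\geq K$. Hence
\[
\drr(B')\leq\max\{\drr(D),\dimnuc(B)/K\}<\eps.\qedhere
\]
\end{proof}

\subsection{The universal coefficient theorem}
For simple quotients of finitely generated groups the UCT is due to Eckhardt and Gillaspy \cite{EG} and to Eckhardt \cite{Eckhardt24}. To pass to inductive limits we need it for all quotients, so we include a proof. The vanishing argument in it goes back to Howe \cite{Howe}.

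Let $\mathcal N$ be the class of separable nuclear algebras that satisfy the UCT. It contains the separable type I algebras, is closed under Morita equivalence and countable inductive limits, and has the two-out-of-three property for extensions \cite{RS}. If a countable amenable group $\Gamma$ acts on a separable nuclear algebra $C$, and $C\rtimes F\in\mathcal N$ for all finite $F\leq\Gamma$, then $C\rtimes\Gamma\in\mathcal N$. This follows from \cite{HK} and \cite[Section 9]{MN}. By the stabilization trick \cite{PR}, the same holds for twisted actions.

\begin{proposition}\label{prop:uct}
If $H$ is finitely generated and virtually nilpotent, then every quotient of $C^*(H)$ belongs to $\mathcal N$.
\end{proposition}
\begin{proof}
We induct on $h(H)$, the case of finite groups being trivial. By the two-out-of-three property, the induction hypothesis also covers ideals of quotients. It suffices to show that every nonzero quotient $B$ of $C^*(H)$ has a nonzero ideal in $\mathcal N$, since each quotient then has a countable composition series with subquotients in $\mathcal N$.

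Let $N\nor H$ be torsion free, nilpotent and of finite index, and let $Z=Z(N)$. The action of $H$ on $\widehat Z$ factors through $H/N$, and the invariant elements of $C^*(Z)$ are central in $C^*(H)$. So in a primitive quotient the spectrum of $Z$ is a single finite orbit. Call a primitive ideal \emph{generic} if this orbit consists of faithful characters.

\medskip\noindent\textbf{Case 1: the generic ideals are not dense in $\Prim(B)$.} Every non-generic primitive ideal contains one of the countably many central elements
\[
c_z=\prod_{gN\in H/N}(u_{gzg^{-1}}-1),\qquad 1\neq z\in Z.
\]
Since $\Prim(B)$ is a Baire space, some $c_z$ annihilates a nonzero ideal $J$ of $B$. Let $B_1$ be the quotient of $B$ by the annihilator of $J$, so that $J$ is an essential ideal of $B_1$. Let $Y\subseteq\widehat Z$ be the spectrum of $Z$ in $B_1$. As $c_z$ vanishes on $Y$, there are a nonempty open set $U\subseteq Y$ and a conjugate $z'$ of $z$ with $\chi(z')=1$ for all $\chi\in U$. By shrinking $U$ around a point with minimal stabilizer, we may assume that each element of $H$ either fixes $U$ pointwise or moves it to a disjoint set. Let $H_0$ be the pointwise stabilizer of $U$.

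The hereditary subalgebra $C\subseteq B_1$ generated by $C_0(U)$ is the closed span of the $C_0(U)u_g$ with $g\in H_0$. The normal closure $L$ of $z'$ in $H_0$ is infinite and acts trivially on $C$ by multiplication. So $C$ is an ideal in a quotient of $C^*(H_0/L)$, and $h(H_0/L)<h(H)$. By induction the nonzero ideal $C\cap J$ of $C$ belongs to $\mathcal N$. It is hereditary in $J$, and hence Morita equivalent to a nonzero ideal of $B$.

\medskip\noindent\textbf{Case 2: the generic ideals are dense.} Let $F\nor H$ consist of the elements with finite conjugacy class. We claim that a trace $\tau$ on a generic primitive quotient vanishes on $H\setminus F$.

Write $\tau=\sum_\chi\tau_\chi$, where $\tau_\chi(g)=\tau(p_\chi u_g)$ and $p_\chi$ is the spectral projection of $Z$ for the faithful character $\chi$. The function $\tau_\chi$ is supported on the stabilizer $H_\chi\supseteq N$. On $H_\chi$ it is positive definite and conjugation invariant, and $\tau_\chi(zg)=\chi(z)\tau_\chi(g)$ for $z\in Z$. Consequently $\tau_\chi(g)=0$ in each of the following situations:
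\begin{enumerate}
\item[(a)] two distinct $N$-conjugates of $g$ differ by an element of $Z$;
\item[(b)] $g$ has $N$-conjugates $g_1,g_2,\dots$ with $\tau_\chi(g_i^{-1}g_k)=0$ for $i\neq k$.
\end{enumerate}
The second case follows from Bessel's inequality in the GNS space. Elements of $Z_2(N)\setminus Z$ satisfy (a). If $g\in Z_{j+1}(N)\setminus Z_j(N)$ with $j\geq2$, choose $x\in N$ with $[x,g]\notin Z_{j-1}(N)$ and put $g_i=x^igx^{-i}$. Since $Z_j(N)/Z_{j-1}(N)$ is torsion free, $g_i^{-1}g_k\in Z_j(N)\setminus Z$ for $i\neq k$. By (b) and induction on $j$, $\tau_\chi$ vanishes on $N\setminus Z$. Finally, an element $g\in H_\chi\setminus F$ has infinitely many $N$-conjugates, all lying in $gN$. So either (a) or (b) applies to it. This proves the claim.

By Theorem \ref{thm:groupfacts}(1) each primitive quotient is simple, so it has a faithful trace. The kernel $I$ of $C^*(H)\to B$ is therefore the set of $a$ with $\tau(a^*a)=0$ for all $\tau$ in a family of traces that vanish off $F$. It follows that $a\in I$ if and only if $\mathbb E(a^*a)\in I$, where $\mathbb E:C^*(H)\to C^*(F)$ is the canonical expectation. So $\mathbb E$ descends to an expectation of $B$ onto the image $B_F$ of $C^*(F)$. The natural surjection from the twisted crossed product $B_F\rtimes H/F$ onto $B$ intertwines the expectations. The expectation on the crossed product is faithful by amenability, so this surjection is an isomorphism. The group $F$ is finitely generated with finite conjugacy classes, and hence virtually abelian. So the crossed products of $B_F$ by finite subgroups of $H/F$ are subhomogeneous, and $B\in\mathcal N$.
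\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group with a locally nilpotent subgroup of finite index, and let $A$ be an infinite dimensional simple quotient of $C^*(G)$. Then $A$ is $\JS$-stable, satisfies the UCT and has $\dr(A)\leq1$. In particular $A$ is determined by its Elliott invariant among unital, separable, simple, nuclear, $\JS$-stable C*-algebras that satisfy the UCT.
\end{theorem}
\begin{proof}
The algebra $A$ has no nonzero finite dimensional representation. By Proposition \ref{prop:groupslow} and Theorem \ref{thm:slow} it is nuclear and $\JS$-stable and has a trace. It is an inductive limit of quotients of C*-algebras of finitely generated virtually nilpotent groups, so it satisfies the UCT by Proposition \ref{prop:uct}. Theorem \ref{thm:dr1} gives $\dr(A)\leq1$. The last statement is the classification theorem \cite{GLN,EGLN,TWW,CETWW,CGSTW}.
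\end{proof}

\begin{corollary}
Let $\pi$ be an irreducible representation of a countable virtually nilpotent group $G$. Then $C^*_\pi(G)$ is simple, has decomposition rank at most one and satisfies the UCT.
\end{corollary}
\begin{proof}
The algebra is simple by Theorem \ref{thm:groupfacts}(1). Either it is a matrix algebra or Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:main} fails if we only assume that the finitely generated subgroups of $G$ are virtually nilpotent, or even virtually abelian. Villadsen \cite{Villadsen} constructed a simple inductive limit $A$ of algebras $M_{n_i}(C(X_i))$, with diagonal connecting maps, whose ordered $K_0$-group is not weakly unperforated. Such an algebra is not $\JS$-stable \cite{Rordam04}. The products of a permutation matrix and a diagonal unitary form a virtually abelian group that generates $M_{n_i}(C(X_i))$. The connecting maps send each of these groups into the next. So $A$ is generated by a countable, locally virtually abelian group of unitaries.
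\end{remark}

\section{Questions and Comments}\label{sec:comments}

We close with three questions that our methods leave open.

\begin{question}
Does $\rc(A)\leq\frac12\drr(A)$ hold for every separable unital $A$ of finite nuclear dimension, with the radius of comparison defined through the Cuntz semigroup?
\end{question}

The QTS hypothesis enters through Lemma \ref{lem:stable}, where it guarantees that the room left in $b$ is full. It cannot be dropped from Corollary \ref{cor:sr}, because the Cuntz algebra $\mathcal O_2$ has nuclear dimension one and infinite stable rank.

\begin{question}
Let $G$ be countable and locally nilpotent. Is every quotient of $C^*(G)$ without elementary subquotients $\JS$-stable?
\end{question}

Proposition \ref{prop:groupslow} does not require simplicity, so such a quotient has slow nuclear dimension growth. However, Corollary \ref{cor:comparison} only compares elements with full ones. A positive answer would seem to need a version that works inside ideals.

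\begin{question}
For which countable amenable groups are all infinite dimensional simple quotients of $C^*(G)$ $\JS$-stable?
\end{question}

Theorem \ref{thm:main} and \cite{EW} give two large classes of such groups. Remark \ref{rem:sharp} shows that the property does not pass to increasing unions, and the examples of Giol and Kerr \cite{GK} indicate that it should not be expected of wreath products with infinite base and acting groups. In view of Theorem \ref{thm:slow}, the relevant invariant may be the rate at which the first Betti numbers of finite index subgroups grow, relative to their index, inside the finitely generated subgroups of $G$.

\begin{thebibliography}{99}

\bibitem{APTV} R. Antoine, F. Perera, H. Thiel and E. Vilalta, \emph{Pure C*-algebras}, arXiv:2406.11052.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on C*-algebras}, J. Funct. Anal. 45 (1982).

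\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear C*-algebras}, arXiv:2307.06480.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple C*-algebras}, Invent. Math. 224 (2021).

\bibitem{CLMW} F. Chan, S. J. Lippert, I. Moutzouris and E. Weld, \emph{Nuclear dimension and rigidity results for virtually abelian groups}, arXiv:2504.20850.

\bibitem{Eckhardt24} C. Eckhardt, \emph{C*-algebras generated by representations of virtually nilpotent groups}, Adv. Math. 444 (2024).

\bibitem{EG} C. Eckhardt and E. Gillaspy, \emph{Irreducible representations of nilpotent groups generate classifiable C*-algebras}, M\"unster J. Math. 9 (2016).

\bibitem{EGM} C. Eckhardt, E. Gillaspy and P. McKenney, \emph{Finite decomposition rank for virtually nilpotent groups}, Trans. Amer. Math. Soc. 371 (2019).

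\bibitem{EM} C. Eckhardt and P. McKenney, \emph{Finitely generated nilpotent group C*-algebras have finite nuclear dimension}, J. Reine Angew. Math. 738 (2018).

\bibitem{EW} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv:2408.07223.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable C*-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\JS$-stable C*-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact C*-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

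\bibitem{Howe} R. Howe, \emph{On representations of discrete, finitely generated, torsion-free, nilpotent groups}, Pacific J. Math. 73 (1977).

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Infinite non-simple C*-algebras: absorbing the Cuntz algebra $\mathcal O_\infty$}, Adv. Math. 167 (2002).

\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004).

\bibitem{LM} A. Lubotzky and A. Magid, \emph{Varieties of representations of finitely generated groups}, Mem. Amer. Math. Soc. 58 (1985), no. 336.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{OAI1} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, \url{github.com/openai/math}.

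\bibitem{OPR} E. Ortega, F. Perera and M. R{\o}rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a C*-algebra}, Int. Math. Res. Not. IMRN (2012).

\bibitem{PR} J. Packer and I. Raeburn, \emph{Twisted crossed products of C*-algebras}, Math. Proc. Cambridge Philos. Soc. 106 (1989).

\bibitem{Poguntke} D. Poguntke, \emph{Discrete nilpotent groups have a $T_1$ primitive ideal space}, Studia Math. 71 (1981/82).

\bibitem{Rieffel} M. Rieffel, \emph{Dimension and stable rank in the $K$-theory of C*-algebras}, Proc. London Math. Soc. 46 (1983).

\bibitem{Robert} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011).

\bibitem{RR} L. Robert and M. R{\o}rdam, \emph{Divisibility properties for C*-algebras}, Proc. London Math. Soc. 106 (2013).

\bibitem{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\JS$-stability of non-simple C*-algebras}, Trans. Amer. Math. Soc. 369 (2017).

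\bibitem{Rordam92} M. R{\o}rdam, \emph{On the structure of simple C*-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992).

\bibitem{Rordam04} M. R{\o}rdam, \emph{The stable and the real rank of $\JS$-absorbing C*-algebras}, Internat. J. Math. 15 (2004).

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987).

\bibitem{Thiel} H. Thiel, \emph{Ranks of operators in simple C*-algebras with stable rank one}, Comm. Math. Phys. 377 (2020).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. 185 (2017).

\bibitem{Toms06} A. Toms, \emph{Flat dimension growth for C*-algebras}, J. Funct. Anal. 238 (2006).

\bibitem{Toms09} A. Toms, \emph{Comparison theory and smooth minimal C*-dynamics}, Comm. Math. Phys. 289 (2009).

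\bibitem{Toms11} A. Toms, \emph{$K$-theoretic rigidity and slow dimension growth}, Invent. Math. 183 (2011).

\bibitem{Villadsen} J. Villadsen, \emph{Simple C*-algebras with perforation}, J. Funct. Anal. 154 (1998).

\bibitem{Winter12} W. Winter, \emph{Nuclear dimension and $\JS$-stability of pure C*-algebras}, Invent. Math. 187 (2012).

\bibitem{WZ09} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).

\bibitem{WZ10} W. Winter and J. Zacharias, \emph{The nuclear dimension of C*-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
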